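\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algorithmic}
\usepackage[authoryear,round]{natbib}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ts}{\theta^{\star}}
\newcommand{\vs}{v^{\star}}

\title{\bf Heavy-tailed Linear Regression with Unknown Covariance\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider linear regression from $n$ samples in dimension $d$, when both the covariates and
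the noise are heavy-tailed and the covariance of the design is unknown and arbitrarily
ill-conditioned. Median-of-means tournaments attain the sub-Gaussian error
$\sigma\sqrt{(d+\log(1/\delta))/n}$ with probability $1-\delta$, but they are not known to be
computable in polynomial time. Their efficient substitutes need a known or well-conditioned
covariance, or else at least $d\log(1/\delta)$ samples. We give a polynomial-time algorithm that
screens the covariates by a leave-one-out incoherence test and then runs gradient descent on
Huberized scores. Under only second moment and small-ball conditions, it attains the
sub-Gaussian error for all $n\gtrsim d$ and all $\delta\ge e^{-\sqrt n}$. Its error is
$O(\sigma)$ as soon as $n\gtrsim d+\sqrt d\log(1/\delta)$. Assuming the hardness of the planted
sparse vector problem, neither square root can be improved by a polynomial factor, so the full
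guarantee of the tournaments is unattainable in polynomial time. The same reduction rules out
efficient sub-Gaussian covariance estimation.
\end{abstract}

\tableofcontents

\section{Introduction}

Regression data in finance, genomics and imaging often have heavy tails, in the predictors as
well as in the response. The predictors also tend to be strongly correlated, in a way that the
analyst does not know beforehand. One would like an estimator whose accuracy is affected by
neither feature, and which can be computed.

Suppose we observe $n$ independent copies $(x_i,y_i)$ of a pair $(X,Y)\in\R^d\times\R$ with
\[
Y=X^\top\ts+\xi,\qquad \Sigma=\E[XX^\top],
\]
where the noise $\xi$ is uncorrelated with $X$ and has level $\sigma$. The excess prediction risk
of an estimate $\widehat\theta$ equals $\|\widehat\theta-\ts\|_\Sigma^2$, where
$\|v\|_\Sigma^2=v^\top\Sigma v$. Write $L=\log(1/\delta)$. For Gaussian data and $n\gtrsim d+L$,
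least squares satisfies
\begin{equation}\label{eq:subg}
\|\widehat\theta-\ts\|_\Sigma\lesssim\sigma\sqrt{\frac{d+L}{n}}
\qquad\text{with probability at least }1-\delta,
\end{equation}
whatever $\Sigma$ and $\ts$ may be. With heavy tails its error grows polynomially in $1/\delta$.
\citet{LM20} and \citet{LL20} showed that \eqref{eq:subg} can be restored under a few moment
conditions, for all $n\gtrsim d+L$ and without knowledge of $\Sigma$. Their estimators solve
nonconvex min-max problems. Whether such guarantees can be had in polynomial time has been a
central question of heavy-tailed statistics; see \citet{LM19} and \citet{CHKRT20}. For mean
estimation the answer is yes \citep{Hop20}. This paper addresses regression with unknown $\Sigma$.

Our use of Huber truncation follows \citet{WF22}, who studied matrix completion with finite-variance noise. They
cap the influence of each observation by an adaptive Huber loss and run gradient descent from a
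robust initial point. They show that no row becomes too influential by comparing it with a
sequence built without that row. Here the obstacle is that the influence of a row $x_i$ is
governed by $\|\Sigma^{-1/2}x_i\|_2$, which cannot be observed. A loosely analogous leave-one-out
comparison is a step of our algorithm: a row is kept only if the other rows reproduce it with
uniformly small coefficients.

\subsection{Comparison with prior theory}

\paragraph{Inadequacy of prior works.}
Adaptive Huber regression attains \eqref{eq:subg} for sub-Gaussian covariates \citep{SZF20}. For
heavy-tailed covariates, \citet{CHKRT20} attain it when the design is isotropic, its moments have
sum-of-squares certificates, and $n\gtrsim d\sqrt L$ up to logarithms. \citet{Dep20} and
\citet{PJL25} reach the optimal sample size when $\Sigma$ is known. \citet{CATJFB20} and
\citet{ORT22} allow an unknown $\Sigma$, but their bounds deteriorate with its condition number.

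Efficient methods that are free of the condition number pay for the confidence level
multiplicatively. This is true of the median-of-means estimator of \citet{HS16}. It is also true
if one first whitens the data with the covariance estimator of \citet{OR19}. Both routes need
$n\gtrsim dL$, which for $n\asymp d$ allows only a constant failure probability. Three questions
remain.
\begin{enumerate}
\item \emph{Can a polynomial-time estimator attain \eqref{eq:subg} for an arbitrary unknown
$\Sigma$ from $n\ll dL$ samples?}
\item \emph{How small can the failure probability be?}
\item \emph{Does the statistical sample size $n\asymp d+L$ suffice in polynomial time?}
\end{enumerate}

\paragraph{Our contribution.}
We answer the first question affirmatively, with no complexity assumption. Our estimator attains
\eqref{eq:subg} for all $n\gtrsim d$ and $\delta\ge e^{-\sqrt n}$, and it has error $O(\sigma)$
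whenever $n\gtrsim d+\sqrt d\,L$. Table~\ref{table} compares it with earlier work.

Our answers to the other two questions are conditional on the planted sparse vector conjecture.
Among the failure probabilities $e^{-n^\alpha}$, those at which \eqref{eq:subg} is efficiently
attainable for all $n\gtrsim d$ are exactly the ones with $\alpha\le1/2$. The sample size needed
to reach error $O(\sigma)$ in polynomial time is $d+\sqrt d\,L$, up to a factor $d^{o(1)}$. Thus
the answer to the third question is no.

\begin{table}[t]
\centering
\caption{Guarantees for heavy-tailed designs, with $L=\log(1/\delta)$. Logarithmic factors are
suppressed for earlier work, and the moment assumptions differ between rows.}\label{table}
\vspace{0.6em}
\small
\begin{tabular}{lcccc}
\toprule
 & Efficient & $\Sigma$ & Sample size & $\|\widehat\theta-\ts\|_\Sigma/\sigma$\\
\midrule
\citet{LM20} & no & arbitrary & $d+L$ & $\sqrt{(d+L)/n}$\\
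\citet{HS16} & yes & arbitrary & $dL$ & $\sqrt{dL/n}$\\
\citet{CHKRT20} & yes & identity & $d\sqrt L+L$ & $\sqrt{(d+L)/n}$\\
\citet{Dep20} & yes & known & $d+L$ & $\sqrt{(d+L)/n}$\\
\textbf{This paper} & yes & arbitrary & $d+\sqrt d\,L$ & $\sqrt{(d+L)/n}+\sqrt d\,L/n$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Paper organization and notation}

Section~\ref{sec:main} describes the model, the algorithm and the theorems.
Section~\ref{sec:prior} discusses related work and the origin of our tools.
Section~\ref{sec:sketch} derives the upper bounds from five lemmas and explains the lower bounds.
Section~\ref{sec:disc} lists what remains open. The appendices contain all remaining proofs.

We write $\|\cdot\|_2$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm, and
$\|v\|_M=(v^\top Mv)^{1/2}$. For a random variable, $\|Z\|_{L^r}=(\E|Z|^r)^{1/r}$. We put
$[n]=\{1,\dots,n\}$. The symbol $\lesssim$ hides a factor that depends only on the parameter $\mu$
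of Assumption~\ref{ass}, and at most polynomially. The Huber function $\rho_\tau(t)$ equals
$t^2/2$ for $|t|\le\tau$ and $\tau|t|-\tau^2/2$ otherwise. Its derivative $\psi_\tau$ clips $t$ to
$[-\tau,\tau]$.

\section{Robust linear regression and main results}\label{sec:main}

\subsection{Model and algorithm}

\paragraph{Model.}
The matrix $\Sigma$ is finite and nonsingular, and $\ts$ is arbitrary.

\begin{assumption}\label{ass}
There are $\mu\ge1$ and $\sigma>0$ such that the following hold.
\begin{enumerate}
\item \textbf{\emph{(Small-ball design)}} $\|v\|_\Sigma\le\mu\,\E|X^\top v|$ for all $v\in\R^d$.
\item \textbf{\emph{(Heavy-tailed noise)}} $\E[\xi X]=0$, $\E[\xi^2]\le\sigma^2$ and
$\E[\xi^2XX^\top]\preceq\sigma^2\Sigma$.
\end{enumerate}
\end{assumption}

By H\"older's inequality, the first condition follows from the usual equivalence of the $L^4$ and
$L^2$ norms of linear forms. It requires no moment beyond the second. The two noise bounds hold if
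$\E[\xi^2\mid X]\le\sigma^2$. The noise may be asymmetric and may depend on $X$, and the
regression function need not be linear.

\paragraph{Algorithm.}
The first stage rests on the following notion.

\begin{definition}[Leave-one-out incoherence]
An index $i\in\cJ\subseteq[n]$ is $\lambda$-incoherent in $\cJ$ if
\begin{equation}\label{eq:loo}
|x_i^\top v|\le\lambda\sum_{j\in\cJ\setminus\{i\}}|x_j^\top v|\qquad\text{for all }v\in\R^d.
\end{equation}
\end{definition}

Comparing support functions shows that \eqref{eq:loo} holds if and only if
$x_i=\sum_{j\in\cJ\setminus\{i\}}c_jx_j$ for some coefficients $|c_j|\le\lambda$. It can therefore
be tested by a linear program. Algorithm~\ref{alg} has three stages.
\begin{itemize}
\item \emph{Leave-one-out screening.} Rows that violate \eqref{eq:loo} with
$\lambda\asymp\sqrt d/n$ are deleted one at a time. The use of first powers matters. A cap of
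order $d/n$ on the classical leverage lets about $n/d$ rows take over a direction. Under
\eqref{eq:loo} this takes about $n/\sqrt d$ rows.
\item \emph{Robust initialization.} Least absolute deviations on the surviving rows gives an
estimate with error $O(\sigma)$.
\item \emph{Gradient descent.} Huber's weights cap each residual separately. The weights in
\eqref{eq:sdp} cap the scores $r_ix_i$ jointly, in every direction, while discarding as little
mass as possible. This stage uses all $n$ rows, because screening could bias the fit of a
misspecified model.
\end{itemize}
The constants $C_\lambda,C_\Theta,C_w$ depend only on $\mu$ and are fixed in \eqref{eq:const}.

\begin{algorithm}[t]
\caption{Huberized gradient descent with leave-one-out screening}\label{alg}
\begin{algorithmic}
\STATE \textbf{Input}: $(x_i,y_i)_{i\le n}$, $\mu$, $\sigma$. Put $\lambda=C_\lambda\sqrt d/n$,
$\eta=d/n$ and $t_0=\lceil n^2/d\rceil$.
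\STATE \textbf{Screening}: start from $\cJ=[n]$. While some $i\in\cJ$ is not $\lambda$-incoherent
in $\cJ$, delete it. Then set
\[
\|v\|_{\cJ}=\frac1n\sum_{i\in\cJ}|x_i^\top v|,\qquad M=\frac1n\sum_{i\in\cJ}x_ix_i^\top .
\]
If $M$ is singular, return $0$.
\STATE \textbf{Initialization}: let $\theta^0$ minimize $\sum_{i\in\cJ}|y_i-x_i^\top\theta|$, and
put $\Theta=\{\theta:\|\theta-\theta^0\|_{\cJ}\le C_\Theta\sigma\}$.
\STATE \textbf{Gradient updates}: for $t=0,\dots,t_0-1$, put $r_i=y_i-x_i^\top\theta^t$. Find a
feasible point $w$ of
\begin{equation}\label{eq:sdp}
\underset{w\in[0,1]^n}{\text{maximize}}\ \sum_{i=1}^nw_i
\qquad\text{subject to}\qquad \frac1n\sum_{i=1}^nw_ir_i^2x_ix_i^\top\preceq C_w\sigma^2M
\end{equation}
whose value is within $1$ of the optimum, and set
\begin{equation}\label{eq:gd}
g^t=\frac1n\sum_{i=1}^nw_ir_ix_i,\qquad
\theta^{t+1}=\arg\min_{\theta\in\Theta}\|\theta-\theta^t-\eta M^{-1}g^t\|_M .
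\end{equation}
\STATE \textbf{Output}: $\widehat\theta=t_0^{-1}\sum_{t<t_0}\theta^t$.
\end{algorithmic}
\end{algorithm}

\subsection{Theoretical guarantees}

We begin with the range in which the error is exactly sub-Gaussian.

\begin{theorem}\label{thm:main}
Suppose Assumption~\ref{ass} holds and $n\ge Cd$, where $C$ is a large enough constant depending
only on $\mu$. For every $\delta\in[e^{-\sqrt n},1/2]$, with probability at least $1-\delta$ the
output of Algorithm~\ref{alg} satisfies
\[
\|\widehat\theta-\ts\|_\Sigma\le C\sigma\sqrt{\frac{d+\log(1/\delta)}{n}} .
\]
\end{theorem}

\begin{itemize}
\item \textbf{Minimax optimality.} The error has the order that is optimal for Gaussian data, and
there are no logarithmic factors in the error or in the sample size.
\item \textbf{No dependence on conditioning.} Neither the bound nor the number of iterations
involves the spectrum of $\Sigma$ or the size of $\ts$. The error is proportional to $\sigma$,
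however small $\sigma$ is.
\item \textbf{Polynomial time.} The algorithm solves $O(n^2)$ linear, convex quadratic and
semidefinite programs of polynomial size. It does not take $\delta$ as an input.
\end{itemize}

The next theorem covers smaller $\delta$, and also allows gross corruption.

\begin{theorem}\label{thm:general}
Suppose Assumption~\ref{ass} holds, and that an adversary who sees the sample replaces at most
$n_{\rm out}$ of the pairs $(x_i,y_i)$. Let $\delta\in(0,1/2]$ and
$k=n_{\rm out}+\lceil\log_2(8/\delta)\rceil$. There is a constant $C$, depending only on $\mu$,
such that if
\begin{equation}\label{eq:size}
n\ge C\big(d+\sqrt d\,k\big),
\end{equation}
then with probability at least $1-\delta$,
\begin{equation}\label{eq:rate}
\|\widehat\theta-\ts\|_\Sigma\le C\sigma\varepsilon_n,\qquad
\varepsilon_n=\sqrt{\frac{d+k}{n}}+\frac{\sqrt d\,k}{n}.
\end{equation}
\end{theorem}

The second term of $\varepsilon_n$ is at most the first when $k\le\max\{\sqrt n,\,n/d\}$.

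\begin{remark}[Unknown noise level]
The proof is deterministic on the event of Lemma~\ref{lem:event}. That event also gives
\eqref{eq:rate}, with $\sigma'$ in place of $\sigma$, for the output $\widehat\theta_{\sigma'}$ on
any input $\sigma'\ge\sigma$. On it, the computable norm $\|\cdot\|_\cJ$ is equivalent to
$\|\cdot\|_\Sigma$. Hence Lepski's rule applies, given $k$ and a finite dyadic grid with a point in
$[\sigma,2\sigma]$. Select the smallest grid point $\sigma'$ with
$\|\widehat\theta_{\sigma'}-\widehat\theta_{\sigma''}\|_\cJ\le C'\sigma''\varepsilon_n$ for all
larger grid points $\sigma''$. For large $C'$ the point in $[\sigma,2\sigma]$ qualifies, so
\eqref{eq:rate} persists up to a constant.
\end{remark}

\subsection{Computational limits}

In the \emph{planted sparse vector} problem $\mathsf{PSV}(N,D,q)$, a unit vector $\vs\in\R^D$ is
drawn uniformly and one observes
\begin{equation}\label{eq:psv}
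a_i=h_i+u_i\vs,\qquad h_i\sim\cN(0,I-\vs v^{\star\top}),\qquad
u_i\sim(1-q)\delta_0+q\,\cN(0,1/q),\qquad i\le N .
\end{equation}
Here $\delta_0$ is the point mass at zero, and all $h_i,u_i$ are independent given $\vs$.
Equivalently, the sparse vector $u$ is hidden in a random $D$-dimensional subspace of $\R^N$. The
problem has a long history \citep{SWW12,DH14,BKS14,HSSS16}. Known polynomial-time methods stop at
$qD\approx\sqrt N$, and this is the conjectured threshold \citep{MW25}.

\begin{conjecture}\label{conj}
Fix $\epsilon>0$, and let $N\ge D$ and $D^{\epsilon-1}\sqrt N\le q\le1/2$. No randomized
polynomial-time algorithm for $\mathsf{PSV}(N,D,q)$ returns a unit vector $\widehat v$ with
$|\widehat v^\top\vs|\to1$ in probability as $D\to\infty$.
\end{conjecture}

The nonzero $u_i$ are Gaussian because lattice methods can exploit discrete values
\citep{ZSWB22}. Lemma~\ref{lem:ld} checks that the low-degree evidence of \citet{MW25} applies to
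this version.

\begin{theorem}\label{thm:hard}
Assume Conjecture~\ref{conj}. Fix $\epsilon\in(0,1/2)$ and $A\ge2$, and let $n$ and
$\delta=e^{-L}$ depend on $d$, with $2d\le n\le d^A$. Let $\mathcal P$ be the class of
distributions that satisfy Assumption~\ref{ass} with $\mu=2$ and whose noise is symmetric and
independent of $X$. No polynomial-time estimator, even one that is given $\sigma$, guarantees
\begin{equation}\label{eq:weak}
\PP\big(\|\widehat\theta-\ts\|_\Sigma\le d^A\sigma\big)\ge1-\delta
\end{equation}
for all large $d$ in either of the following cases:
\begin{enumerate}
\item[(i)] over $\mathcal P$, when $n\le d^{1/2-\epsilon}L$;
\item[(ii)] over the members of $\mathcal P$ with $\|X^\top v\|_{L^8}\le3\|v\|_\Sigma$ for all
$v$, when $n\le d^{-\epsilon}\min\{(dL)^{2/3},d^2\}$.
\end{enumerate}
\end{theorem}

There is no adversary in Theorem~\ref{thm:hard}. Part (i) matches the sample size
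\eqref{eq:size}: slightly below it, even an error polynomially larger than $\sigma$ is out of
reach. Part (ii) applies when $n=Cd$ and $L=n^\alpha$ with any $\alpha>1/2$. So the range of
$\delta$ in Theorem~\ref{thm:main} has the best possible exponent, even with eight moments.

The same argument applies to covariance estimation. Under $L^4$--$L^2$ equivalence the error
$\|\Sigma\|\sqrt{(d+L)/n}$ is statistically attainable \citep{AZ24,OR24}. \citet{CHKRT20} raised
the question of attaining such a rate efficiently.

\begin{theorem}\label{thm:cov}
Assume Conjecture~\ref{conj}. Fix $\epsilon\in(0,1/2)$ and $A\ge2$, and suppose that
$d^{1/2+2\epsilon}\le L\le d^2$ and $(dL)^{2/3}\le n\le d^A$. Consider the centered distributions
on $\R^d$ with $\|X^\top v\|_{L^4}\le2\|v\|_\Sigma$ for all $v$. No polynomial-time estimator
guarantees, over this class and for all large $d$, that
\[
\|\widehat\Sigma-\Sigma\|\le d^{-\epsilon}\,\|\Sigma\|\,\frac{(dL)^{1/3}}{\sqrt n}
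\qquad\text{with probability at least }1-e^{-L}.
\]
\end{theorem}

At $L=d$, this lower bound exceeds the statistical rate by a factor of order $d^{1/6-\epsilon}$.

\section{Prior arts}\label{sec:prior}

The results closest to ours are those in Table~\ref{table}. \citet{LM19} survey the statistical
theory, and \citet{TLSJ26} treat noise without a variance. Under adversarial corruption,
sum-of-squares methods handle an unknown covariance when the moments are certifiable and the sample
size is a higher power of $d$ \citep{BP21}. \citet{DHPT25} obtain trade-offs between the sample
size and the corruption rate for Gaussian data. Computational barriers under corruption appear in
\citet{HM13} and \citet{DKS19}, and \citet{CdO22} relate planted sparse vectors to the
certification of regression designs. For uncorrupted heavy-tailed data, \citet{CHKRT20} give
low-degree evidence against improving their median-of-means approach. Theorems~\ref{thm:hard}
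and~\ref{thm:cov} concern all efficient estimators.

Several of our tools are borrowed. The test \eqref{eq:loo} is dual to the $\ell_1/\ell_\infty$
program of \citet{SWW12} and \citet{DH14}, where the sparsity $1/\sqrt d$ also appears.
\citet{AGNR15} use the first absolute moment, through the centroid body, to precondition
heavy-tailed data. Repeated deletion by quadratic leverage is due to \citet{DV04}. Our analysis of
the initial point uses the classical breakdown condition for $\ell_1$ regression. The principle
that light error tails imply resistance to outliers is also classical; see \citet{HJKP90} for
both. Programs of the form \eqref{eq:sdp} come from robust mean estimation \citep{CDG19}, and
descent with robust gradients from \citet{PSBR20}. The minimax and Gaussian rounding argument in
Lemma~\ref{lem:stab} follows \citet{DL22} and \citet{DKP20}. The new points are that $\ell_1$
screening recovers the unknown geometry at high confidence, that the crude matrix $M$ then
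suffices for the optimal rate, and that the resulting threshold is the computational one.

\section{Proof sketch}\label{sec:sketch}

Algorithm~\ref{alg} commutes with invertible linear maps of the covariates and with rescaling of
the response. In Sections~\ref{sec:hub}--\ref{sec:local} and Appendix~\ref{app:alg} we therefore
take $\Sigma=I$ and $\sigma=1$, and we assume \eqref{eq:size}. For every observed pair, corrupted
or not, put $\xi_i=y_i-x_i^\top\ts$. Set
\[
K=d+k,\qquad \tau=\sqrt{n/K},\qquad \gamma=\frac1{8\mu^2},\qquad z_i=\sqrt{1+\xi_i^2}\;x_i .
\]

\subsection{Huberized moments}\label{sec:hub}

All the probability in the upper bound is in the first lemma. It is essential that only $k$
observations are left out, rather than $d+k$.

\begin{lemma}[A typical subsample]\label{lem:event}
There is an absolute constant $C_0\ge1$ such that, with probability at least $1-\delta$, some
$\cG\subseteq[n]$ with $|\cG|\ge n-k$ has the following properties for all unit vectors $v$:
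\begin{subequations}
\begin{align}
\#\{i\in\cG:|x_i^\top v|\ge1/(2\mu)\}&\ge\gamma n,\label{eq:Ea}\\
\textstyle\sum_{i\in\cG}\rho_\tau(z_i^\top v)&\le C_0n,\label{eq:Eb}\\
\textstyle\sum_{i\in\cG}\big(\|x_i\|_2^2/d+|\xi_i|\big)&\le C_0n,\label{eq:Ec}\\
\textstyle\big\|\sum_{i\in\cG}\min\{1,d/\|x_i\|_2^2\}\,x_ix_i^\top\big\|&\le C_0(n+d\log d),
\label{eq:Ed}\\
\textstyle\big\|\sum_{i\in\cG}\xi_ix_i\big\|_2&\le C_0\sqrt{nK}.\label{eq:Ee}
\end{align}
\end{subequations}
\end{lemma}

Lemmas~\ref{lem:stab}--\ref{lem:mono} are deterministic statements on this event. Put $C_1=8C_0$.

\begin{lemma}[Stability under reweighting]\label{lem:stab}
Let $v$ be a unit vector.
\begin{enumerate}
\item[(i)] If $u\in[0,1]^{\cG}$ and $\sum_iu_i\le m$, then
$\sum_{i\in\cG}u_i|z_i^\top v|\le C_1\sqrt{n(m+K)}$.
\item[(ii)] For $t>0$, $\#\{i\in\cG:|z_i^\top v|>t\}\le C_1(n/t^2+K)$.
\item[(iii)] There is $w^\circ\in[0,1]^n$, supported on $\cG$, with
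$\sum_{i\le n}(1-w_i^\circ)\le C_1K$ and $\sum_iw_i^\circ z_iz_i^\top\preceq C_1nI$.
\item[(iv)] If $w\in[0,1]^{\cG}$ and $\sum_{i\in\cG}(1-w_i)\le\gamma n/2$, then
$\sum_{i\in\cG}w_i|x_i^\top v|$ and $\sum_{i\in\cG}w_i(x_i^\top v)^2$ are both at least
$\gamma^2n$.
\end{enumerate}
\end{lemma}

We can now fix the constants:
\begin{equation}\label{eq:const}
C_\lambda=\frac{2\sqrt{C_0}}{\gamma^{5/2}},\quad C_\Theta=4C_0,\quad B=\frac{8C_0}{\gamma^2},\quad
H=\max\Big\{2B\sqrt{\frac{C_1}{\gamma}},\frac{2C_1^{3/2}}{\gamma^2}\Big\},\quad
C_w=\frac{2C_1H^2}{\gamma^2}.
\end{equation}
We take the constant in \eqref{eq:size} large enough that
\begin{equation}\label{eq:small}
k\lambda\le1/4\qquad\text{and}\qquad3C_1K\le\gamma n/4 .
\end{equation}

\subsection{Leave-one-out screening and initialization}

Screening does what an oracle with access to $\Sigma$ would do. It keeps the typical rows, and it
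removes every row whose Mahalanobis norm is much larger than $\sqrt d$.

\begin{lemma}[Incoherence of the surviving rows]\label{lem:screen}
For any order of deletions,
\begin{gather}
\gamma^2\|v\|_2\le\|v\|_\cJ\le3C_1\|v\|_2\quad\text{for all }v,\qquad
\max_{i\in\cJ}\|x_i\|_2\lesssim\sqrt d,\label{eq:norm}\\
M\succeq\gamma^2I,\qquad \|M\|\lesssim1+\frac{d(k+\log d)}{n}.\label{eq:M}
\end{gather}
\end{lemma}

The norm $\|\cdot\|_\cJ$ is thus accurate up to constants, while $M$ may overestimate $\Sigma$ by
a factor of order $\sqrt d$ in some directions. We use the former to localize the iterates.

\begin{lemma}[Initialization]\label{lem:init}
One has $\ts\in\Theta$, and $\|\theta-\ts\|_2\le B$ for every $\theta\in\Theta$.
\end{lemma}

\subsection{Local geometry}\label{sec:local}

The next lemma plays the role of restricted strong convexity. It holds uniformly on $\Theta$, so
no sample splitting is needed.

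\begin{lemma}[Restricted monotonicity]\label{lem:mono}
Let $\theta\in\Theta$, and let $g$ be the vector obtained at $\theta$ from \eqref{eq:sdp} and
\eqref{eq:gd}. For a constant $C_2\lesssim1$,
\[
g^\top(\ts-\theta)\ge\frac{\gamma^2}4\|\theta-\ts\|_2^2-C_2\varepsilon_n^2 .
\]
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
By Cauchy--Schwarz and the constraint in \eqref{eq:sdp}, $|v^\top g^t|\le\sqrt{C_w}\|v\|_M$ for
all $v$. Hence $\|M^{-1}g^t\|_M^2\le C_w$. The set $\Theta$ is closed and convex and contains
$\ts$, so the projection in \eqref{eq:gd} gives
\[
\|\theta^{t+1}-\ts\|_M^2\le\|\theta^t-\ts\|_M^2-2\eta\,(g^t)^\top(\ts-\theta^t)+\eta^2C_w .
\]
Sum over $t$ and use Lemma~\ref{lem:init}. Since $\eta t_0\ge n$, and $\|M\|\lesssim d$ by
\eqref{eq:M},
\[
\frac1{t_0}\sum_{t<t_0}(g^t)^\top(\ts-\theta^t)\le\frac{B^2\|M\|}{2\eta t_0}+\frac{\eta C_w}2
\lesssim\frac dn\le\varepsilon_n^2 .
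\]
Lemma~\ref{lem:mono} and Jensen's inequality now yield
$\|\widehat\theta-\ts\|_2^2\lesssim\varepsilon_n^2$. This proves Theorem~\ref{thm:general}.

In Theorem~\ref{thm:main} we have $n_{\rm out}=0$ and $k\le8L\le8\sqrt n$. Then
$\sqrt d\,k/n\le8\sqrt{d/n}$. So \eqref{eq:size} holds once $n/d$ is large, and the first term of
$\varepsilon_n$ dominates up to a constant.
\end{proof}

\subsection{Change of measure}

For the lower bounds, we regress the last coordinate of $a_i$ in \eqref{eq:psv} on the other
coordinates. The rows with $u_i=0$ obey an exact linear relation that reveals $\vs$. We then
construct a legitimate regression model in which the remaining rows are possible, but only with
polynomially small probability. An estimator of sufficiently high confidence must succeed even
when about $qn$ such rows occur.

\begin{lemma}[Transfer of confidence]\label{lem:change}
Let $Q_0,Q_1,P$ be probability measures and $Q=(1-q)Q_0+qQ_1$. Suppose that
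$P\ge(1-q)Q_0+\beta Q_1$ for some $\beta\in(0,1]$. If a randomized procedure fails with
probability at most $\delta$ under $P^{\otimes n}$, then for every $m\ge0$ it fails under
$Q^{\otimes n}$ with probability at most
\[
\PP\big(\mathrm{Bin}(n,q)>m\big)+\beta^{-m}\delta .
\]
\end{lemma}

Appendix~\ref{app:hard} applies this with $\beta=d^{-O(1)}$ and $m\asymp qn$. The bound then
tends to zero when $qn\to\infty$ and $L\gg qn\log d$.

\section{Discussion}\label{sec:disc}

We have located the confidence exponent and the sample size at which heavy-tailed regression with
unknown covariance ceases to be tractable. The following points are not settled here.
\begin{itemize}
\item \emph{The intermediate range.} When $\max\{\sqrt n,n/d\}\ll L\ll n/\sqrt d$, our estimator
is consistent, but its error bound $\sigma\sqrt d\,L/n$ exceeds \eqref{eq:subg}. We do not know
whether this loss is necessary. The range is empty when $n\asymp d$.
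\item \emph{More moments.} For $n\gg d$, part (ii) of Theorem~\ref{thm:hard} is weaker than
part (i). Designs with higher moments may admit a sample size between $d+L+(dL)^{2/3}$ and
$d+\sqrt d\,L$.
\item \emph{The hardness assumption.} Theorems~\ref{thm:hard} and~\ref{thm:cov} are reductions from
an average-case conjecture. It would be desirable to base them on a worst-case assumption.
\end{itemize}

\appendix

\section{Proofs for the algorithm}\label{app:alg}

\subsection{Proof of Lemma~\ref{lem:event}}

In this proof $(x_i,\xi_i)$ denotes the sample before corruption. The set $\cG$ will avoid the
corrupted indices, so the conclusions hold for the observed sample too. Put
$\ell=\lceil\log_2(8/\delta)\rceil\le k$. We use Lemma~\ref{lem:tools}, and $C$ denotes an absolute
constant.

\begin{enumerate}
\item \emph{Expectations.} Let $F_1,F_2,F_3$ be the left-hand sides of \eqref{eq:Eb},
\eqref{eq:Ec} and \eqref{eq:Ed} with $[n]$ in place of $\cG$, the first one maximized over unit
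$v$. We have $\E[z_iz_i^\top]\preceq2I$. The function $\rho_\tau$ is $\tau$-Lipschitz, and
$0\le\rho_\tau(t)\le t^2/2$. Symmetrization with Rademacher signs $s_i$ and the contraction
inequality give
\[
\E F_1\le n+2\tau\,\E\Big\|\sum_is_iz_i\Big\|_2\le n+2\tau\sqrt{2nd}\le4n .
\]
Also $\E F_2\le2n$, and Lemma~\ref{lem:tools}(iv) gives $\E F_3\le2n+d\log d$. Let $\mathcal A$ be
the set of samples on which each $F_j$ is at most six times its bound. By Markov's inequality,
$\PP(\mathcal A)\ge1/2$.

\item \emph{The set $\cG$.} Apply Lemma~\ref{lem:tools}(i). With probability at least
$1-\delta/2$, there are two samples in $\mathcal A$ such that, outside a set of at most $\ell$
indices, each observation equals the corresponding observation in one of the two. Obtain $\cG$ by
removing these indices and the corrupted ones. Then $|\cG|\ge n-k$. All summands in $F_1,F_2,F_3$
are nonnegative or positive semidefinite. A sum over $\cG$ is therefore at most the total of the
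corresponding sums over the two samples. This proves \eqref{eq:Eb}--\eqref{eq:Ed} with constant
$48$.

\item \emph{Small-ball property.} For unit $v$ we have $\E|X^\top v|\ge1/\mu$, so the
Paley--Zygmund inequality gives $\PP(|X^\top v|\ge1/(2\mu))\ge1/(4\mu^2)=2\gamma$. The sets
$\{x:|x^\top v|\ge1/(2\mu)\}$ are unions of two half-spaces, and so have VC dimension $O(d)$. By
Lemma~\ref{lem:tools}(ii), with probability at least $1-e^{-\ell}$ each of them contains at least
$2\gamma n-C\sqrt{nK}$ sample points. At most $k$ of these lie outside $\cG$. Now \eqref{eq:Ea}
follows from \eqref{eq:size}.

\item \emph{The score at $\ts$.} For unit $v$ put $f_v(x,\xi)=\psi_\tau(\xi x^\top v)$. Then
$|f_v|\le\tau$ and $\E f_v^2\le1$. Since $\E[\xi X]=0$ and $|t-\psi_\tau(t)|\le t^2/\tau$, the
Huberization bias is $|\E f_v|\le1/\tau$. Symmetrization and contraction give
$\E\sup_v|\sum_i(f_v(x_i,\xi_i)-\E f_v)|\le4\sqrt{nd}$. By Lemma~\ref{lem:tools}(iii), with
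probability at least $1-e^{-\ell}$,
\[
\sup_v\Big|\sum_{i\le n}f_v(x_i,\xi_i)\Big|
\le\frac n\tau+C\big(\sqrt{nd}+\sqrt{n\ell}+\tau\ell\big)\le C'\sqrt{nK}.
\]
Restricting the sum to $\cG$ changes it by at most $k\tau\le\sqrt{nK}$. Moreover
$|t-\psi_\tau(t)|\le\rho_\tau(t)/\tau$ and $|\xi_ix_i^\top v|\le|z_i^\top v|$. So removing the
clipping on $\cG$ changes the sum by at most $48n/\tau=48\sqrt{nK}$. This proves \eqref{eq:Ee}.
\end{enumerate}
The total failure probability is at most $\delta/2+2e^{-\ell}\le\delta$. \qed

\subsection{Proof of Lemma~\ref{lem:stab}}

(i) For $0\le s\le\tau$ one has $s|t|\le\rho_\tau(t)+s^2/2$. Take $s=bu_i$, where
$b=\sqrt{n/(m+K)}\le\tau$, and sum over $\cG$. By \eqref{eq:Eb},
\[
b\sum_{i\in\cG}u_i|z_i^\top v|\le C_0n+b^2m/2\le(C_0+1/2)n .
\]

(ii) Each index counted contributes at least $\min\{t,\tau\}^2/2$ to \eqref{eq:Eb}. So there are
at most $2C_0(n/t^2+K)$ of them.

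(iii) Fix $\Pi\succeq0$ with unit trace. Put $b_i=(z_i^\top\Pi z_i)^{1/2}$ and let
$h\sim\cN(0,\Pi)$, so that $b_i=\sqrt{\pi/2}\,\E_h|z_i^\top h|$. We use the inequality
$\rho_\tau(ct)\le\max\{1,c^2\}\rho_\tau(t)$, Jensen's inequality and \eqref{eq:Eb} to get
\[
\sum_{i\in\cG}\rho_\tau(b_i)\le\frac\pi2\,\E_h\sum_{i\in\cG}\rho_\tau(z_i^\top h)
\le\frac\pi2\,C_0n\,\E_h\max\{1,\|h\|_2^2\}\le\pi C_0n .
\]
The weights $w_i=\mathbf 1\{i\in\cG,\ b_i\le\tau\}$ therefore satisfy
\[
\sum_iw_ib_i^2\le2\pi C_0n\le C_1n,\qquad \sum_i(1-w_i)\le k+2\pi C_0n/\tau^2\le C_1K .
\]
Let $\mathcal W$ be the set of $w\in[0,1]^n$ supported on $\cG$ with $\sum_i(1-w_i)\le C_1K$. We
have shown that $\max_\Pi\min_{w\in\mathcal W}\sum_iw_iz_i^\top\Pi z_i\le C_1n$. The objective is
bilinear and both sets are compact and convex. The minimax theorem supplies one $w^\circ$ that
works for every $\Pi$.

(iv) The indices counted in \eqref{eq:Ea} keep a total weight of at least $\gamma n/2$. The two
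sums are thus at least $\gamma n/(4\mu)$ and $\gamma n/(8\mu^2)$. Both numbers are at least
$\gamma^2n$. \qed

\subsection{Proof of Lemma~\ref{lem:screen}}

Let $\cI=\{i\in\cG:\|x_i\|_2^2\le4C_0d/\gamma\}$. By \eqref{eq:Ec},
$|\cG\setminus\cI|\le\gamma n/4$. Since $\gamma n/4\ge1$ by \eqref{eq:small},
Lemma~\ref{lem:stab}(iv) applies to the indicator of $\cI\setminus\{i\}$. For $i\in\cI$ and unit
$v$ it gives
\[
\lambda\sum_{j\in\cI\setminus\{i\}}|x_j^\top v|\ge\lambda\gamma^2n=2\sqrt{C_0d/\gamma}
\ge|x_i^\top v| .
\]
Thus no index of $\cI$ can be deleted while $\cJ\supseteq\cI$. By induction the final set $\cJ$
contains $\cI$. The lower bounds on $\|\cdot\|_\cJ$ and $M$ now follow from
Lemma~\ref{lem:stab}(iv).

When the loop stops, every surviving row is incoherent, so
\begin{equation}\label{eq:surv}
|x_i^\top v|\le\lambda n\|v\|_\cJ\qquad\text{for all }i\in\cJ\text{ and }v\in\R^d .
\end{equation}
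For unit $v$, Lemma~\ref{lem:stab}(i) with $m=n$ gives $\sum_{i\in\cG}|x_i^\top v|\le2C_1n$. At
most $k$ surviving rows lie outside $\cG$, and \eqref{eq:surv} bounds each of them. Hence
\[
\|v\|_\cJ\le2C_1+k\lambda\|v\|_\cJ\le2C_1+\tfrac14\|v\|_\cJ ,
\]
which gives $\|v\|_\cJ\le3C_1$. Substituting this in \eqref{eq:surv} yields $\|x_i\|_2\le R\sqrt d$
for all $i\in\cJ$, where $R=3C_1C_\lambda\ge1$. This proves \eqref{eq:norm}.

For $i\in\cJ$ we now have $R^2\min\{1,d/\|x_i\|_2^2\}\ge1$. Use \eqref{eq:Ed} on $\cJ\cap\cG$ and
the norm bound on $\cJ\setminus\cG$. We obtain $n\|M\|\le R^2C_0(n+d\log d)+kR^2d$, which proves
\eqref{eq:M}. \qed

\subsection{Proof of Lemma~\ref{lem:init}}

Put $\Delta=\theta^0-\ts$. The optimality of $\theta^0$, the triangle inequality, \eqref{eq:surv}
and \eqref{eq:Ec} give
\begin{align*}
0\ge\sum_{i\in\cJ}\big(|\xi_i-x_i^\top\Delta|-|\xi_i|\big)
&\ge\sum_{i\in\cJ\cap\cG}\big(|x_i^\top\Delta|-2|\xi_i|\big)
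-\sum_{i\in\cJ\setminus\cG}|x_i^\top\Delta|\\
&\ge(1-2k\lambda)\,n\|\Delta\|_\cJ-2C_0n .
\end{align*}
By \eqref{eq:small}, $\|\Delta\|_\cJ\le4C_0=C_\Theta$, so $\ts\in\Theta$. Any $\theta\in\Theta$
then has $\|\theta-\ts\|_\cJ\le8C_0$. The lower bound in \eqref{eq:norm} gives
$\|\theta-\ts\|_2\le B$. \qed

\subsection{Proof of Lemma~\ref{lem:mono}}

Put $\Delta=\ts-\theta$ and $D=\|\Delta\|_2\le B$, so that $r_i=\xi_i+x_i^\top\Delta$. We may
assume $D>0$.

We first bound the discarded mass $m=\sum_i(1-w_i)$. Consider the weights
$w_i'=w_i^\circ\mathbf 1\{|x_i^\top\Delta|\le H\}$. On their support
$r_i^2\le2H^2(1+\xi_i^2)$. By Lemma~\ref{lem:stab}(iii) and \eqref{eq:M},
\[
\frac1n\sum_iw_i'r_i^2x_ix_i^\top\preceq2H^2C_1I\preceq C_wM .
\]
So $w'$ is feasible for \eqref{eq:sdp}. The near-optimality of $w$ and Lemma~\ref{lem:stab}(ii)
with $t=H/D$ give
\begin{equation}\label{eq:m}
m\le1+C_1K+C_1\Big(\frac{nD^2}{H^2}+K\Big)\le3C_1K+\frac{C_1nD^2}{H^2}\le\frac{\gamma n}2,
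\end{equation}
where the last step uses \eqref{eq:const} and \eqref{eq:small}. Now write
\[
g^\top\Delta=
\underbrace{\frac1n\sum_{i\in\cG}w_i(x_i^\top\Delta)^2}_{\alpha_1}
+\underbrace{\frac1n\sum_{i\in\cG}w_i\xi_ix_i^\top\Delta}_{\alpha_2}
+\underbrace{\frac1n\sum_{i\notin\cG}w_ir_ix_i^\top\Delta}_{\alpha_3}.
\]
\begin{enumerate}
\item By \eqref{eq:m} and Lemma~\ref{lem:stab}(iv), $\alpha_1\ge\gamma^2D^2$.

\item Write $w_i=1-(1-w_i)$. Then \eqref{eq:Ee}, Lemma~\ref{lem:stab}(i) and the middle bound in
\eqref{eq:m} give
\[
|\alpha_2|\le C_0D\sqrt{\frac Kn}+C_1D\sqrt{\frac{m+K}n}
\le\big(C_0+2C_1^{3/2}\big)D\sqrt{\frac Kn}+\frac{C_1^{3/2}}HD^2 .
\]
By the choice of $H$, the last term is at most $\gamma^2D^2/2$.

\item The sum $\alpha_3$ has at most $k$ terms. Cauchy--Schwarz and the constraint in
\eqref{eq:sdp} give $|\alpha_3|\le D\sqrt{C_wk\|M\|/n}$. We have
$k\log d\le k^2+\log^2d\le k^2+n$, so \eqref{eq:M} implies
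\[
\frac{k\|M\|}n\lesssim\frac kn+\frac{d(k^2+k\log d)}{n^2}\le\frac{k+d}n+\frac{2dk^2}{n^2}
\le2\varepsilon_n^2 .
\]
\end{enumerate}
Altogether $g^\top\Delta\ge\gamma^2D^2/2-C_3D\varepsilon_n$ for some $C_3\lesssim1$. The lemma
follows because $C_3D\varepsilon_n\le\gamma^2D^2/4+C_3^2\varepsilon_n^2/\gamma^2$. \qed

\section{Proofs for the computational limits}\label{app:hard}

Throughout this appendix $d\to\infty$, and
\[
R=d^2,\qquad p=d^{-2A-24},\qquad \sigma=\sqrt p\,R=d^{-A-10}.
\]
Each instance of $\mathsf{PSV}$ below has $d^{-1/2}\le q=o(1)$ and, for large $d$, falls under
Conjecture~\ref{conj} with $\epsilon/5$ in place of $\epsilon$.

\subsection{Proof of Lemma~\ref{lem:change}}

For $S\subseteq[n]$, let $Q_S$ be the product measure with factor $Q_1$ on $S$ and $Q_0$
elsewhere. Expanding the products,
\[
Q^{\otimes n}=\sum_Sq^{|S|}(1-q)^{n-|S|}Q_S,\qquad
P^{\otimes n}\ge\sum_S\beta^{|S|}(1-q)^{n-|S|}Q_S .
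\]
If $|S|\le m$ then $q^{|S|}\le\beta^{|S|-m}$. So the terms of the first sum with $|S|\le m$ total
at most $\beta^{-m}P^{\otimes n}$. The other terms have mass $\PP(\mathrm{Bin}(n,q)>m)$. It remains
to integrate the failure probability given the sample. \qed

\subsection{Proof of Theorem~\ref{thm:hard}}

Suppose a polynomial-time estimator satisfies \eqref{eq:weak}. We use it to solve
$\mathsf{PSV}(N,d+1,q)$. Split $a_i=(x_i,y_i)$ and $\vs=(b,\omega)$, where $x_i,b\in\R^d$. With
probability $1-o(1)$ we have $1/d\le|\omega|\le1/2$, and we condition on such a $\vs$. Put
$\ts=-b/\omega$. Then
\[
\xi_i=y_i-x_i^\top\ts=a_i^\top\vs/\omega=u_i/\omega .
\]
Since $\vs=\omega(-\ts,1)$ and $\|(-\ts,1)\|_2\ge1$, it suffices to find $\widehat\theta$ with
$\|\widehat\theta-\ts\|_2=o(1)$ and to normalize $(-\widehat\theta,1)$. In each part we construct a
law $P$ in the stated class, with parameter $\ts$, noise variance at most $\sigma^2$, and
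$\|v\|_\Sigma\ge\|v\|_2/(2d)$ for all $v$. The event in \eqref{eq:weak} then implies
$\|\widehat\theta-\ts\|_2\le2d^{-9}$. The law $P$ is used only in the analysis.

\paragraph{Part (ii).}
Take $N=n$ and $q=d^{\epsilon/4-1}\sqrt n$, and run the estimator on the rows $(x_i,y_i)$. The
hypotheses give $q\le d^{-\epsilon/4}$ and $\sqrt d\le qn\le d^{-\epsilon}L$.

Let $e=b/\|b\|_2$ and write $x=x^\perp+te$. Then $x^\perp\sim\cN(0,I-ee^\top)$ is independent of
\[
(t,\xi)=(\omega\zeta+\|b\|_2u,\ u/\omega),
\]
where $\zeta\sim\cN(0,1)$ is independent of $u$. A row has law $Q=(1-q)Q_0+qQ_1$, according to
whether $u=0$. Under $Q_0$ we have $t\sim\cN(0,\omega^2)$ and $\xi=0$. Under $Q_1$ the pair
$(t,\xi)$ is centered Gaussian. Its covariance has determinant $1/q\ge1$ and trace at most
$1+d+d^3\le R^2$. Its density is therefore at most $R^2$ times that of $\cN(0,R^2I_2)$.

Define $P$ by keeping the law of $x^\perp$ and drawing, independently,
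\[
t\sim(1-p)\cN(0,\omega^2)+p\,\cN(0,R^2),\qquad \xi\sim(1-p)\delta_0+p\,\cN(0,R^2),
\]
with $X=x^\perp+te$ and $Y=X^\top\ts+\xi$. The noise is symmetric and independent of $X$, with
variance $\sigma^2$. Also $\Sigma\succeq\omega^2I$.

Since $pR^8\le\omega^8$, we have $\E t^8\le210\,\omega^8\le2^8(\E t^2)^4$. Each $X^\top v$ is a
multiple of $t$ plus an independent centered Gaussian. The triangle inequality gives
$\|X^\top v\|_{L^8}\le2\sqrt2\|v\|_\Sigma$. Since $pR^2=o(\omega^2)$, the first mixture component
alone gives $\E|X^\top v|\ge(\sqrt{2/\pi}-o(1))\|v\|_\Sigma$. So $P$ belongs to the class in
part (ii).

Keeping two of the four mixture components of $P$, and using $2p\le q$, we get
\[
P\ge(1-p)^2Q_0+p^2R^{-2}Q_1\ge(1-q)Q_0+p^2R^{-2}Q_1 .
\]
Apply Lemma~\ref{lem:change} with $m=2qn$. On the observed rows, the event in \eqref{eq:weak}
fails with probability at most $e^{-qn/3}+\exp(O(qn\log d)-L)=o(1)$. This contradicts
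Conjecture~\ref{conj}.

\paragraph{Part (i).}
Take $N=C_4d$, for a large absolute integer $C_4$, and $q=d^{(\epsilon-1)/2}$. Draw $n$ rows
uniformly with replacement from the instance, and run the estimator on them. Here
$\sqrt d\le qn\le d^{-\epsilon/2}L$.

Let $\cI_0=\{i:u_i=0\}$ and $\cI_1=[N]\setminus\cI_0$. With probability $1-o(1)$,
\[
1\le|\cI_1|\le2qN,\qquad \max_i\|x_i\|_2\le R,\qquad\max_i|\xi_i|\le R .
\]
Given $\cI_0$, the rows $x_i$ with $i\in\cI_0$ are independent $\cN(0,\Sigma_0)$ vectors, where
$\Sigma_0=I-bb^\top\succeq\omega^2I$. By Lemma~\ref{lem:tools}(v), with probability $1-o(1)$ and
for all $v$,
\begin{equation}\label{eq:inl}
\frac1{|\cI_0|}\sum_{i\in\cI_0}|x_i^\top v|\ge\frac34\|v\|_{\Sigma_0},\qquad
\frac1{|\cI_0|}\sum_{i\in\cI_0}(x_i^\top v)^2\le2\|v\|_{\Sigma_0}^2 .
\end{equation}
Condition on an instance with all these properties. The resampled rows are independent with law
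$(1-q')Q_0+q'Q_1$. Here $Q_j$ is uniform on the rows in $\cI_j$, and
$q'=|\cI_1|/N\in[1/N,2q]$.

Define $P$ as follows. The covariate $X$ is uniform on $\{x_i\}_{i\in\cI_0}$ with probability
$1-p$, and uniform on $\{x_i\}_{i\in\cI_1}$ otherwise. Independently, $\xi=0$ with probability
$1-p$. Otherwise $\xi=\pm\xi_j$, with a uniform sign and a uniform $j\in\cI_1$. Put
$Y=X^\top\ts+\xi$. The noise is symmetric and has variance at most $pR^2=\sigma^2$. By
\eqref{eq:inl},
\[
\E|X^\top v|\ge\tfrac34(1-p)\|v\|_{\Sigma_0},\qquad
\|v\|_\Sigma^2\le(2+pR^2d^2)\|v\|_{\Sigma_0}^2 .
\]
Since $4\sqrt2/3<2$, we have $P\in\mathcal P$ for large $d$. The first inequality also gives
$\|v\|_\Sigma\ge\|v\|_2/(2d)$. Each row in $\cI_1$ has $P$-mass at least $p^2/(2|\cI_1|^2)$, and
$2p\le q'$. Hence
\[
P\ge(1-q')Q_0+\frac{p^2}{2N}\,Q_1 .
\]
Lemma~\ref{lem:change} with $m=4qn$ bounds the failure probability by
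$e^{-2qn/3}+\exp(O(qn\log d)-L)=o(1)$. This again contradicts Conjecture~\ref{conj}. \qed

\subsection{Proof of Theorem~\ref{thm:cov}}

Take $N=\lfloor d^{-\epsilon}(dL)^{2/3}\rfloor$, $q=d^{\epsilon/4-1}\sqrt N$ and $\nu=N/(2n)$. Then
$d\le N\le d^{2-\epsilon}$, $\sqrt d\le qN\le d^{-\epsilon}L$, and $d^{-A}\le\nu\le1/2$.

Given an instance of $\mathsf{PSV}(N,d,q)$, generate $n$ vectors as follows. For each one, draw a
fresh $\zeta\sim\cN(0,I)$. With probability $1-\nu$ output $\zeta$. Otherwise output
$\nu^{-1/4}(\zeta+a)$, where $a$ is the next unused row. The rows run out with probability $o(1)$.
Up to this error in total variation, and given $\vs$, the outputs are independent with law
$(1-\nu q)Q_0+\nu qQ_1$. Here, with $V=\vs v^{\star\top}$ and
$\nu'=\nu(1-q)/(1-\nu q)\in[\nu/2,\nu]$,
\[
Q_0=(1-\nu')\cN(0,I)+\nu'\cN\big(0,\nu^{-1/2}(2I-V)\big),\qquad
Q_1=\cN\big(0,\nu^{-1/2}(2I+(q^{-1}-1)V)\big).
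\]
Let $P=(1-p)Q_0+pQ_1$. In every unit direction, its second moment is at least $1$. Its fourth
moment is at most $3\{1+4+p\nu^{-1}(1+q^{-1})^2\}\le16$. So $P$ lies in the stated class. Its
covariance is $\Sigma=c_1I-c_2V$, where $c_1\le3$ and
\[
c_2=\nu^{-1/2}\{(1-p)\nu'-p(q^{-1}-1)\}\ge\sqrt\nu/3 .
\]
The error allowed in the theorem is $O(d^{-\epsilon/2}\sqrt\nu)=o(c_2)$. By the Davis--Kahan
theorem, a unit bottom eigenvector $\widehat v$ of any symmetric estimate this accurate has
$|\widehat v^\top\vs|\to1$. Symmetrizing an estimate does not increase its error.

Since $p\le\nu q$, Lemma~\ref{lem:change} applies with mixing weight $\nu q$, $\beta=p$ and
$m=2\nu qn=qN$. The estimator fails on the generated sample with probability at most
$o(1)+\exp(O(qN\log d)-L)=o(1)$. This contradicts Conjecture~\ref{conj}. \qed

\section{Technical lemmas}

\begin{lemma}\label{lem:tools}
Let $Z_1,\dots,Z_n$ be i.i.d., let $\ell\ge1$, and let $C,c>0$ be suitable absolute constants.
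\begin{enumerate}
\item[(i)] Suppose a set $\mathcal A$ of samples has probability at least $1/2$. With probability
at least $1-4\cdot2^{-\ell}$, there are $z',z''\in\mathcal A$ with
$\#\{i:Z_i\notin\{z_i',z_i''\}\}\le\ell$.
\item[(ii)] Consider a class of sets of VC dimension $V$. With probability at least $1-e^{-\ell}$,
every $S$ in the class satisfies $|\#\{i:Z_i\in S\}-n\PP(Z_1\in S)|\le C\sqrt{n(V+\ell)}$.
\item[(iii)] Let $F=\sup_f|\sum_i(f(Z_i)-\E f)|$, over a separable class with $|f|\le\tau$ and
$\E f^2\le1$. Then $F\le C(\E F+\sqrt{n\ell}+\tau\ell)$ with probability at least $1-e^{-\ell}$.
\item[(iv)] If the $Z_i$ are $d\times d$ matrices with $0\preceq Z_i\preceq bI$, then
$\E\|\sum_iZ_i\|\le2n\|\E Z_1\|+b\log d$.
\item[(v)] Let $Z_i\sim\cN(0,I_d)$ and $n\ge Cd$. With probability at least $1-2e^{-cn}$, all unit
$v$ satisfy $\sum_i|Z_i^\top v|\ge3n/4$ and $\sum_i(Z_i^\top v)^2\le2n$.
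\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is control by two points \citep[Theorem 3.1.1]{Tal95}. Parts (ii) and (iii) are the VC
inequality and Bousquet's inequality \citep[Chapters 12 and 13]{BLM13}. Part (iv) is the matrix
Chernoff bound \citep[Theorem 5.1.1]{Tro15}. For (v), contraction shows that
$\sup_v|\sum_i|Z_i^\top v|-n\sqrt{2/\pi}|$ has mean at most $4\sqrt{nd}$. It is a
$\sqrt n$-Lipschitz function of the data. The spectral norm of the data matrix is $1$-Lipschitz and
has mean at most $\sqrt n+\sqrt d$. Gaussian concentration gives both claims, as
$\sqrt{2/\pi}>3/4$.
\end{proof}

The last lemma is evidence for Conjecture~\ref{conj} and is not used in any proof.

\begin{lemma}\label{lem:ld}
In the range of Conjecture~\ref{conj}, let $f$ be a polynomial of degree at most $D^{\epsilon/2}$
with mean zero and unit variance when $a_1,\dots,a_N$ are independent $\cN(0,I_D)$ vectors. Then
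its mean under \eqref{eq:psv} is $o(1)$, uniformly in $f$.
\end{lemma}

\begin{proof}
Let $\mathsf h_j$ be the orthonormal Hermite polynomials, and let $v,v'$ be independent uniform
unit vectors. By the Hermite expansion in \citet{MW25}, the squared mean is at most
\[
\sum_{1\le t\le D^{\epsilon/2}}\E(v^\top v')^t
\sum_{\alpha\in\mathbb N^N:\,|\alpha|=t}\ \prod_{i\le N}\big(\E\,\mathsf h_{\alpha_i}(u_1)\big)^2 .
\]
The coefficients of odd order and of order two vanish. Write $u_1=\sqrt s\,\zeta$, with
$\zeta\sim\cN(0,1)$ and $s\in\{0,1/q\}$. Then
$|\E\,\mathsf h_{2j}(u_1)|\le|\E(s-1)^j|\le2q^{1-j}$ for $j\ge2$.

For $t=2m$, a nonzero term has $r\le m/2$ nonzero indices and is at most $4^rq^{2r-2m}$. There are
at most $N^r$ choices of positions, and at most $2^m$ compositions of $m$. Since $Nq^2\ge1$, the
inner sum is at most $2^m(4Nq^2)^{m/2}q^{-2m}=(4\sqrt N/q)^m$. Finally
$\E(v^\top v')^{2m}\le(m/D)^m$. The total is at most
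$\sum_{2\le m\le D^{\epsilon/2}}(4mD^{-\epsilon})^m=o(1)$.
\end{proof}

\end{document}
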